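\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\Pb}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\B}{{\bf B}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\pt}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\title{Subdiffusive passage times and transversal fluctuations in the first passage percolation model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study first passage percolation on $\Z^2$ with independent passage times whose common distribution $F$ has an exponential moment and satisfies $F(0)<p_c$. For a point $u$ on the boundary of the limit shape, Zhang (2007) bounded the transversal fluctuation exponent in terms of the left and right curvature exponents by $\xi(u)\le 1-\max\{\kappa^-(u),\kappa^+(u)\}/2$. We show that there is an absolute constant $\delta>0$ such that
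$$\xi(u)\le 1-(1/2+\delta)\max\{\kappa^-(u),\kappa^+(u)\}$$
for all such $F$ and $u$. In particular, every such $F$ has a direction with $\xi(u)<3/4$.

The improvement comes from a bound on the passage time $T({\bf 0},x)$ that needs no assumption on the shape. In every direction, $T({\bf 0},x)$ is within $C\|x\|^{1/2-\delta}$ of the time constant $\mu(x)$ with overwhelming probability, and its variance is at most $C\|x\|^{1-2\delta}$. For these distributions, this answers in two dimensions a question of Kesten (1993).
\end{abstract}

\section{Introduction of the model and results.}

In the model of Hammersley and Welsh (1965), the nearest-neighbor edges $e$ of $\Z^2$ carry independent non-negative {\em passage times} $t(e)$ with a common distribution $F$. The passage time $T(\gamma)$ of a path $\gamma$ is the sum of $t(e)$ over its edges. For two vertices $x$ and $y$, let
$$T(x,y)=\inf\{T(\gamma):\gamma\mbox{ is a path from $x$ to $y$}\}.$$
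A path that attains the infimum is called {\em optimal}. We extend $T$ to $\R^2$ by moving each point to a nearest vertex. Throughout the paper we assume that
\begin{equation}\label{ass}
F(0)<p_c=1/2\quad\mbox{and}\quad\int e^{\lambda x}\,dF(x)<\infty\mbox{ for some }\lambda>0.
\end{equation}
We write $\|\cdot\|$ for the Euclidean norm. The letters $C$ and $C_i$ denote positive constants that may change from line to line. They may depend on $F$ and on the parameters indicated, but never on $x$, $n$ or $N$.

Under (\ref{ass}), optimal paths exist, and the {\em time constant}
$$\mu(x)=\lim_{n\to\infty}\E T({\bf 0},nx)/n$$
is a norm on $\R^2$ that is invariant under the symmetries of the lattice (see Kesten (1986)). Its unit ball $\B$ is the {\em limit shape}. By the theorem of Cox and Durrett (1981), $\B$ is the almost sure limit of $B(t)/t$, where $B(t)=\{v:T({\bf 0},v)\le t\}$.

For $u\in\partial\B$, let $h_n(u)$ be the largest distance from the line $\R u$ to a vertex on an optimal path from ${\bf 0}$ to $nu$. As in Newman and Piza (1995), the {\em transversal} and {\em longitudinal exponents} are
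\begin{align*}
\xi(u)&=\inf\{s>0:\liminf_n\Pb[h_n(u)\le n^s]>0\},\\
\chi(u)&=\sup\{s\ge0:\liminf_n n^{-2s}\Var(T({\bf 0},nu))>0\},
\end{align*}
with $\sup\emptyset=0$. For continuous $F$, the predicted values are $\xi=2/3$ and $\chi=1/3$.

The known upper bounds on $\xi(u)$ depend on how $\partial\B$ bends at $u$. Let ${\bf S}$ be a supporting line of $\B$ at $u$, and let $v$ be one of the two unit vectors parallel to ${\bf S}$. For $0<l\le1$, we say that $u$ has at least an {\em $l$-curvature} on the side of $v$ if, for some $C>0$ and $s_0>0$,
\begin{equation}\label{curv}
\mu(u+sv)\ge1+Cs^{1/l}\quad\mbox{for }0\le s\le s_0.
\end{equation}
The {\em curvature exponents} $\kappa^-(u)$ and $\kappa^+(u)$ are the suprema of such $l$ on the left and on the right of $u$. They were introduced by Zhang (2007). He states (\ref{curv}) in terms of the radial gap between ${\bf S}$ and $\partial\B$, which is comparable to $\mu(u+sv)-1$, and he takes ${\bf S}$ to be an extreme supporting line. We allow any supporting line, which can only increase $\kappa^\pm(u)$.

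Newman and Piza (1995) call $u$ a {\em direction of curvature} if $\B$ lies in a disc whose boundary passes through $u$. In that case $\kappa^\pm(u)\ge1/2$, and they proved that $\xi(u)\le3/4$. The main theorem of Zhang (2007) extends this to
\begin{equation}\label{zhang}
\xi(u)\le1-\max\{\kappa^-(u),\kappa^+(u)\}/2\quad\mbox{for all }u\in\partial\B.
\end{equation}
The factor $1/2$ in (\ref{zhang}) comes from the following two estimates, which we also use. For all non-zero $x\in\Z^2$ and all $\lambda\ge0$,
\begin{equation}\label{kesten}
\Pb\left[|T({\bf 0},x)-\E T({\bf 0},x)|\ge\lambda\|x\|^{1/2}\right]\le C_1e^{-C_2\lambda},
\end{equation}
\begin{equation}\label{alex}
0\le\E T({\bf 0},x)-\mu(x)\le C\|x\|^{1/2}\log(2\|x\|).
\end{equation}
The first goes back to Kesten (1993); in this form it follows from Theorem 1.1 of Damron, Hanson and Sosoe (2014). The second is Theorem 3.2 of Alexander (1997).

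Kesten (1993, Remark 1) asked whether $\Var(T({\bf 0},x))\le C\|x\|^{1-\epsilon}$ for some $\epsilon>0$; see also Question 13 in Auffinger, Damron and Hanson (2017). Benjamini, Kalai and Schramm (2003) obtained the bound $C\|x\|/\log\|x\|$ for two-valued passage times. It was extended to general $F$ by Bena\"{\i}m and Rossignol (2008) and by Damron, Hanson and Sosoe (2015). The logarithm in (\ref{alex}) was reduced to its square root by Damron and Kubota (2016) and by Tessera (2018). None of these results changes an exponent.

A power was first gained by Basu, Sidoravicius and Sly (2026), for a rotationally invariant model in the plane. Armstrong and Bou-Rabee (2026a) gave a shorter proof that works in all dimensions. They report there that their companion paper (2026b) answers Kesten's question on the lattice in directions where $\mu$ satisfies a non-degenerate $C^{2,\alpha}$ condition, and that this condition is not known for any $F$. For exponential passage times, OpenAI (2026) has announced that $\B$ is strictly convex with a $C^1$ boundary, but these properties do not imply that condition.

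In this paper we gain a power for every $F$ satisfying (\ref{ass}), with no hypothesis on $\B$. From now on,
$$\delta=10^{-55}.$$

\noindent{\bf Theorem 1.} {\em Suppose that $F$ satisfies (\ref{ass}). Let $u\in\partial\B$ and $q=\max\{\kappa^-(u),\kappa^+(u)\}$. For every $\epsilon>0$ there is $C=C(F,u,\epsilon)$ such that, for all $n$,}
$$\Pb\left[h_n(u)\ge n^{1-(1/2+\delta)q+\epsilon}\right]\le C\exp(-n^{\delta/30}).$$

A point of $\partial\B$ farthest from the origin is a direction of curvature. So Theorem 1 has the following consequence.

\medskip\noindent{\bf Corollary 1.} {\em Under (\ref{ass}), for all $u\in\partial\B$,
$$\xi(u)\le1-(1/2+\delta)\max\{\kappa^-(u),\kappa^+(u)\}.$$
In every direction of curvature, and hence in at least one direction, $\xi(u)\le3/4-\delta/2$.}

\medskip
This is strictly stronger than (\ref{zhang}) whenever (\ref{zhang}) gives a bound below $1$. We derive it from the next two theorems, which improve the exponents in (\ref{kesten}) and (\ref{alex}).

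\medskip\noindent{\bf Theorem 2.} {\em Under (\ref{ass}), there is $C=C(F)$ such that, for all $x\in\Z^2$,
$$\Var(T({\bf 0},x))\le C\|x\|^{1-2\delta}$$
and}
$$\Pb\left[|T({\bf 0},x)-\E T({\bf 0},x)|\ge\|x\|^{1/2-\delta}\right]\le C\exp(-\|x\|^{\delta/10}).$$

\noindent{\bf Theorem 3.} {\em Under (\ref{ass}), there is $C=C(F)$ such that, for all $x\in\Z^2$,}
$$0\le\E T({\bf 0},x)-\mu(x)\le C\|x\|^{1/2-\delta}.$$

These two theorems and the Borel--Cantelli lemma give a faster rate in the shape theorem.

\medskip\noindent{\bf Corollary 2.} {\em Under (\ref{ass}), $\chi(u)\le1/2-\delta$ for all $u\in\partial\B$. Moreover, with probability $1$, for all large $t$,}
$$(t-Ct^{1/2-\delta})\B\subset B(t)\subset(t+Ct^{1/2-\delta})\B.$$

\noindent{\bf Remark 1.} We have not tried to optimize $\delta$. Our proof uses planarity, and we make no claim in higher dimensions. Theorem 1 gives no information on $\xi(u)$ when $q=0$.

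\medskip\noindent{\bf Remark 2.} Newman and Piza (1995, Theorem 5) proved that $\chi(u)\ge(1-\xi(u))/2$ when $F$ is non-degenerate and its atom at the bottom of its support is subcritical. For these $F$, Corollary 1 raises their lower bound in directions of curvature from $\chi(u)\ge1/8$ to $\chi(u)\ge1/8+\delta/4$.

\medskip\noindent{\bf Remark 3.} We take the following scheme for Theorem 2 from Basu, Sidoravicius and Sly (2026) and Armstrong and Bou-Rabee (2026a): cut the plane into independent strips, and gain a constant factor over the Efron--Stein inequality at each of many scales. The latter paper also carries an exponential moment through the induction, as we do. Both papers use the curvature of the shape to locate the optimal paths.

We avoid curvature by bounding the variance uniformly over boundary conditions. The Efron--Stein inequality then loses nothing from one scale to the next, and we only need to rule out near equality. Near equality would make the passage time almost a sum of independent contributions from the strips. We show that the position of the optimal path would then be determined by the nearby passage times. A comparison of the path with its translates and its reflections shows that this cannot happen. The links between large variance, stability of optimal paths and additive noise are familiar from Chatterjee (2014) and Tsirelson (2004).

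\section{Proof of Theorem 1.}

In this section we assume Theorems 2 and 3, whose proofs do not use Theorem 1. The argument is that of Newman and Piza (1995). The observation that curvature on one side is enough is due to Zhang (2007).

\medskip\noindent{\bf Lemma 1.} {\em Fix $C_0$. With probability at least $1-C\exp(-n^{\delta/30})$,}
$$|T(y,z)-\mu(z-y)|\le Cn^{1/2-\delta}\quad\mbox{\em for all vertices }y,z\in[-C_0n,C_0n]^2.$$

\noindent{\bf Proof.} If $\|z-y\|\ge n^{0.4}$, then by Theorems 2 and 3 the inequality fails with probability at most $C\exp(-n^{\delta/25})$. If $\|z-y\|<n^{0.4}$, then $T(y,z)$ is at most a sum of $2n^{0.4}$ passage times. By (\ref{ass}), for large $n$ it exceeds $n^{0.45}$ with probability at most $\exp(-Cn^{0.45})$. There are at most $Cn^4$ pairs. $\Box$

\medskip\noindent{\bf Proof of Theorem 1.} Take $C_0$ such that $3\B\subset[-C_0,C_0]^2$. Let $n$ be large, and work on the event of Lemma 1. Every optimal path from ${\bf 0}$ to $nu$ stays in $2n\B$. Otherwise its first vertex $y$ outside $2n\B$ would satisfy $T({\bf 0},y)>T({\bf 0},nu)$. This settles the case $q=0$.

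Suppose that $q>0$. Choose $l>q-\epsilon/2$, a supporting line ${\bf S}$ and a vector $v$ for which (\ref{curv}) holds. Let $p$ be the linear functional that equals $1$ on ${\bf S}$, and let $\varphi=\mu-p$. Then $\varphi$ is non-negative, subadditive and positively homogeneous. Also $\varphi(u)=0$ and $p(v)=0$. By (\ref{curv}) and convexity,
\begin{equation}\label{phi1}
\varphi(u+sv)\ge C\min\{s,s_0\}^{1/l}\quad\mbox{for all }s\ge0.
\end{equation}

Let $z$ be a vertex on an optimal path. Then $T({\bf 0},z)+T(z,nu)=T({\bf 0},nu)$, so
\begin{equation}\label{phi2}
\varphi(z)+\varphi(nu-z)=\mu(z)+\mu(nu-z)-n\le Cn^{1/2-\delta}.
\end{equation}
Write $z=\lambda u+sv$, where $|\lambda|=|p(z)|\le2n$. One of $z$ and $nu-z$ has the form $\lambda'u+|s|v$ with $\lambda'\le3n$. Adding $(3n-\lambda')u$ to this vector does not increase $\varphi$. Hence, by (\ref{phi2}),
$$3n\,\varphi\left(u+\frac{|s|}{3n}v\right)\le Cn^{1/2-\delta}.$$
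By (\ref{phi1}), $|s|\le Cn^{1-(1/2+\delta)l}$. The distance from $z$ to $\R u$ is at most $|s|$, and Theorem 1 follows. $\Box$

\section{Lemmas on a chain of strips.}

Let $w$ be either $(0,1)$ or $(-1,1)$, and write
$$\pt{s}{r}=s(1,0)+rw,\qquad\nu=\mu(w).$$
The vertices of $\Z^2$ are the points $\pt{s}{r}$ with integer $s$ and $r$. Along an edge, $s$ changes by at most $1$. We call $r$ the {\em height}. Fix an integer $m\ge2$, and let $\Lambda_i$ be the line $\{s=im\}$.

For $i\in\Z$, the {\em strip} $G_i$ is a planar graph on the vertices with $(i-1)m\le s\le im$. It has two kinds of edges.
\begin{itemize}
\item The edges $e$ of $\Z^2$ with at least one endpoint strictly between $\Lambda_{i-1}$ and $\Lambda_i$. Such an edge costs $t(e)$. If it touches one of the two lines, it may be crossed only in the direction of increasing $s$.
\item The {\em road} edges, which join $y$ to $y+w$ on $\Lambda_{i-1}$ and on $\Lambda_i$. Each costs $\nu$ and may be crossed in either direction.
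\end{itemize}
We regard the $G_i$ as disjoint graphs, so each $\Lambda_i$ appears twice. The two copies of a vertex of $\Lambda_i$ are joined by a one-way {\em gate} of cost zero, from $G_i$ to $G_{i+1}$. Thus a path crosses $G_i$ by following the left road, then the interior, and then the right road, and it never returns. Its {\em height at $\Lambda_i$} is the height at which it leaves $G_i$ or enters $G_{i+1}$.

Let $H_i(u,v)$ be the least cost of a path in $G_i$ from $\pt{(i-1)m}{u}$ to $\pt{im}{v}$. The arrays $H_i$ are independent and identically distributed. A {\em boundary condition} is a function $a:\Z^2\to(-\infty,\infty]$ that is finite on a non-empty finite set. For a given number $n$ of strips, let
\begin{equation}\label{fa}
f_a=\min_{u_0,\dots,u_n\in\Z}\left\{a(u_0,u_n)+\sum_{i=1}^nH_i(u_{i-1},u_i)\right\}.
\end{equation}
These minima are almost surely attained, since $\nu>0$ and $T(y,z)\to\infty$ as $\|z\|\to\infty$. Let $a^h(u,v)=a(u-h,v-h)$. Adding one road edge at each end of a path shows that
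\begin{equation}\label{lip}
|f_{a^1}-f_a|\le2\nu.
\end{equation}

To break ties, we give every edge of every $G_i$, roads included, an independent uniform label in $(0,1)$. Among paths of equal cost, we prefer the one with the smaller sum of labels. A {\em configuration} $\omega$ consists of the passage times and the labels in all strips. Almost surely, whenever one vertex can be reached from another, there is a unique best path between them. A {\em geodesic} is a path that is the best path between any two of its vertices. The best path for (\ref{fa}) is almost surely unique, and it is a geodesic.

\medskip\noindent{\bf Lemma 2.} {\em Let $i<j<l$. Suppose that two geodesics cross $G_{i+1},\dots,G_l$, in configurations that agree on these strips. Let $d_n$ be the difference of their heights at $\Lambda_n$.

(a) If they share a vertex of $G_{i+1}\cup\dots\cup G_j$ and a vertex of $G_{j+1}\cup\dots\cup G_l$, then $d_j=0$.

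(b) If $d_id_j\le0$ and $d_jd_l\le0$, then $d_j=0$.}

\medskip\noindent{\bf Proof.} A path between the two shared vertices in (a) cannot leave $G_{i+1}\cup\dots\cup G_l$. By uniqueness, the geodesics coincide between these vertices, which proves (a).

If $d_id_j\le0$, then $d_{n-1}d_n\le0$ for some $n$ with $i<n\le j$. By planarity, the geodesics share a vertex of $G_n$. The same holds between $j$ and $l$, so (b) follows from (a). $\Box$

\medskip
We need the inequality of van den Berg and Kesten (1985) in the following form, and we recall its proof.

\medskip\noindent{\bf Lemma 3} (van den Berg and Kesten). {\em Let ${\cal P}$ and ${\cal Q}$ be countable families of finite sets of edges of $\Z^2$, with given thresholds $x_P$ for $P\in{\cal P}$ and $y_Q$ for $Q\in{\cal Q}$. Let $A$ be the event that $T(P)\le x_P$ for some $P$, and let $A'$ be the event that $T(Q)\le y_Q$ for some $Q$. The probability that both occur with disjoint $P$ and $Q$ is at most $\Pb[A]\Pb[A']$.}

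\medskip\noindent{\bf Proof.} By monotone convergence, we may assume that the families are finite. One edge $e$ at a time, let the second family use an independent copy $t'(e)$ in place of $t(e)$, and allow $P$ and $Q$ to share $e$. Given all other variables, the event before this change has the form $\{t(e)\le\alpha\}\cup\{t(e)\le\alpha'\}$ with $\alpha,\alpha'\in[-\infty,\infty]$. After the change it contains $\{t(e)\le\alpha\}\cup\{t'(e)\le\alpha'\}$. So its probability does not decrease. At the end the probability is $\Pb[A]\Pb[A']$. $\Box$

\medskip
The next lemma is the main step of the paper. It says that $f_a$ cannot be close to a sum of independent Gaussian contributions from consecutive groups of strips. Let $\Phi$ be the standard normal distribution function, and let
$$k=10^{16},\qquad\epsilon_0=10^{-11}.$$

\noindent{\bf Lemma 4.} {\em Let $\ell\ge1$. Divide $G_1,\dots,G_{10k\ell}$ into $10k$ blocks of $\ell$ consecutive strips, and let $a$ be a boundary condition for these $10k\ell$ strips. There do not exist $c\in\R$, $\sigma\ge2\nu/\epsilon_0$ and random variables $Z_1,\dots,Z_{10k}$, with $Z_j$ determined by the $j$th block, such that
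\begin{equation}\label{gauss}
\sup_z|\Pb[Z_j\le z]-\Phi(z)|\le\epsilon_0\quad\mbox{for all }j
\end{equation}
and}
\begin{equation}\label{add}
\Pb\left[\left|\frac{f_a-c}{\sigma}-\sum_{j=1}^{10k}Z_j\right|>\epsilon_0\right]\le\epsilon_0.
\end{equation}

\noindent{\bf Proof.} Suppose that they exist. For $1\le i\le5$, let $n_i=(2i-1)k\ell$. Let $I_i$ consist of the $k$ blocks just before $\Lambda_{n_i}$ and the $k$ blocks just after it. The five sets $I_i$ are disjoint.

Let $\Gamma^h(\omega)$ be the best path for $a^h$, and let $Y_i^h(\omega)$ be its height at $\Lambda_{n_i}$. We omit $h$ when $h=0$. If $\tau$ translates configurations by $w$, then
\begin{equation}\label{shift}
Y_i^h(\omega)=Y_i(\tau^{-h}\omega)+h.
\end{equation}
Let $\omega^{(i)}$ agree with $\omega$ on $I_i$ and be resampled on all other strips, with independent resamplings for different $i$. Then $\omega^{(1)},\dots,\omega^{(5)}$ are independent, and each has the law of $\omega$. The rest of the proof has a probabilistic part and a geometric part.

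\medskip\noindent{\bf Probability estimate.} Let $\beta=10^{-4}$. We show that, for $1\le i\le5$,
\begin{equation}\label{local}
\Pb[Y_i(\omega)\ne Y_i(\omega^{(i)})]\le2\beta,
\end{equation}
\begin{equation}\label{cont}
\Pb[Y_i(\omega)\ne Y_i^1(\omega)]\le2\beta.
\end{equation}
Let $(\omega',h)$ be $(\omega^{(i)},0)$ for (\ref{local}), and $(\omega,1)$ for (\ref{cont}). Fix one of the two halves of $I_i$. Let ${\cal E}$ be the event that $\Gamma(\omega)$ and $\Gamma^h(\omega')$ share no vertex in this half. By Lemma 2(a), it is enough to show that $\Pb[{\cal E}]\le\beta$.

Consider a block $j$ in this half. The configurations $\omega$ and $\omega'$ agree on it. Define
$$W=\frac{f_a(\omega)-c}{\sigma}-\sum_{j'\ne j}Z_{j'}(\omega),\qquad
W'=\frac{f_{a^h}(\omega')-c}{\sigma}-\sum_{j'\ne j}Z_{j'}(\omega').$$
By (\ref{lip}) and (\ref{add}), each of $W$ and $W'$ is within $2\epsilon_0$ of $Z_j$ with probability at least $1-\epsilon_0$.

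Let $\theta=10^{-5}$, and choose $z$ with $\Phi(z)=\theta$. Let ${\cal F}$ be the $\sigma$-field generated by $\omega$ and $\omega'$ outside block $j$. Given ${\cal F}$, the event $\{W\le z+2\epsilon_0\}$ says that some path across block $j$ costs no more than a threshold depending only on its endpoints. When this event occurs, the part of $\Gamma(\omega)$ in the block is such a path. The same holds for $W'$ and $\Gamma^h(\omega')$. On ${\cal E}$, these two paths are disjoint. We absorb the road costs into the thresholds and apply Lemma 3 to get
$$\Pb[W\le z+2\epsilon_0,\ W'\le z+2\epsilon_0,\ {\cal E}\mid{\cal F}]\le\Pb[W\le z+2\epsilon_0\mid{\cal F}]\;\Pb[W'\le z+2\epsilon_0\mid{\cal F}].$$
Since $Z_j$ is independent of ${\cal F}$, the first factor is at most
$$\Pb[Z_j\le z+4\epsilon_0]+\Pb[|W-Z_j|>2\epsilon_0\mid{\cal F}].$$
Here the first term is at most $\theta+3\epsilon_0$ by (\ref{gauss}), and the second has mean at most $\epsilon_0$. The other factor satisfies the same bound, and both factors are at most $1$. Taking expectations, we obtain
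\begin{equation}\label{bk}
\Pb[Z_j\le z,\ {\cal E}]\le(\theta+3\epsilon_0)^2+4\epsilon_0\le2\theta^2.
\end{equation}

Let $S$ be the number of blocks $j$ in this half with $Z_j\le z$. By (\ref{gauss}) and independence, $\E S\ge k\theta/2$ and $\Var(S)\le2k\theta$. Summing (\ref{bk}) over the $k$ blocks gives
$$2k\theta^2\ge\E[S;{\cal E}]\ge(k\theta/2)\,\Pb[{\cal E}]-(2k\theta)^{1/2}.$$
Thus $\Pb[{\cal E}]\le4\theta+(8/(k\theta))^{1/2}\le\beta$. This proves (\ref{local}) and (\ref{cont}).

\medskip\noindent{\bf Geometric analysis.} We compare $\Gamma(\omega)$ with two families of geodesics in the same configuration. The first family consists of the paths $\Gamma^h(\omega)$. For the second, let $R_h$ be the point reflection
$$R_h\pt{s}{r}=\pt{(n_2+n_3)m-s}{h-r}.$$
It acts on configurations as a measure-preserving involution, and it exchanges $I_i$ with $I_{5-i}$ for $1\le i\le4$. The path $R_h\Gamma(R_h\omega)$, traversed backwards, is a geodesic in $\omega$. Its height at $\Lambda_{n_i}$ is
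$$\bar Y_i^h(\omega)=h-Y_{5-i}(R_h\omega),\qquad1\le i\le4.$$
By invariance, (\ref{local}) also holds for $Y_i^h$ and for $\bar Y_i^h$. Since $R_{h+1}=\tau R_h$, (\ref{shift}) gives $\bar Y_i^{h+1}(\omega)=h-Y_{5-i}^{-1}(R_h\omega)$. So by (\ref{cont}), for all $h$,
\begin{equation}\label{cont2}
\Pb[Y_i^{h+1}\ne Y_i^h]\le2\beta\quad\mbox{and}\quad\Pb[\bar Y_i^{h+1}\ne\bar Y_i^h]\le2\beta.
\end{equation}

Fix one geodesic from either family. Let $D_i$ be the corresponding difference $Y_i-Y_i^h$ or $Y_i-\bar Y_i^h$. Then $D_i(\omega)=D_i(\omega^{(i)})$ with probability at least $1-4\beta$, and the variables $D_i(\omega^{(i)})$ are independent. Hence, for $i<j<l$ and any sets $A,A',A''$,
$$\Pb[D_i\in A,\ D_j\in A',\ D_l\in A'']\ge\Pb[D_i\in A]\,\Pb[D_j\in A']\,\Pb[D_l\in A'']-12\beta.$$
By Lemma 2(b), the left side vanishes for each of the following three choices of sets. Therefore
\begin{align}
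\Pb[D_i\ge0]\;\Pb[D_j<0]\;\Pb[D_l\ge0]&\le12\beta,\label{pat1}\\
\Pb[D_i\le0]\;\Pb[D_j>0]\;\Pb[D_l\le0]&\le12\beta,\label{pat2}\\
\Pb[D_i=0]\;\Pb[D_j\ne0]\;\Pb[D_l=0]&\le12\beta.\label{pat3}
\end{align}

We first use the reflected paths. Let
$$D_i^h=Y_i-\bar Y_i^h=Y_i(\omega)+Y_{5-i}(R_h\omega)-h.$$
Replacing $\omega$ by $R_h\omega$ shows that $D_1^h$ and $D_4^h$ have the same law. The law of $Y_4(R_h\omega)$ does not depend on $h$. So $\Pb[D_1^h\ge0]$ tends to $1$ as $h\to-\infty$ and to $0$ as $h\to\infty$. By (\ref{cont2}), it changes by at most $2\beta$ at each step. We can therefore fix $h$ such that it lies in $[1/3,2/3]$. Then the four events $\{D_1^h\ge0\}$, $\{D_1^h\le0\}$, $\{D_4^h\ge0\}$ and $\{D_4^h\le0\}$ all have probability at least $1/3$. By (\ref{pat1}) and (\ref{pat2}) with $(i,j,l)=(1,2,4)$,
\begin{equation}\label{sym}
\Pb[Y_2(\omega)\ne h-Y_3(R_h\omega)]\le216\beta.
\end{equation}

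For $d\in\Z$, let $\rho_i(d)=\Pb[Y_i^d=Y_i]$. By (\ref{shift}), $\rho_i(-d)=\rho_i(d)$. We apply (\ref{sym}) to $\omega$ and to $\tau^{-d}\omega$, and use $R_h\tau^{-d}=\tau^dR_h$. With probability at least $1-432\beta$,
$$Y_2(\omega)=h-Y_3(R_h\omega)\quad\mbox{and}\quad Y_2^d(\omega)=h-Y_3^{-d}(R_h\omega).$$
It follows that
\begin{equation}\label{rho23}
|\rho_2(d)-\rho_3(d)|\le432\beta\quad\mbox{for all }d.
\end{equation}
We repeat this argument with $n_3+n_4$ in place of $n_2+n_3$, and with the indices $2,3,4,5$ in place of $1,2,3,4$. This gives
\begin{equation}\label{rho34}
|\rho_3(d)-\rho_4(d)|\le432\beta\quad\mbox{for all }d.
\end{equation}

Finally we use the translated paths. We have $\rho_3(0)=1$, and $\rho_3(d)\to0$ as $d\to\infty$ by (\ref{shift}). By (\ref{cont2}), there is $d$ with $1/3\le\rho_3(d)\le2/3$. By (\ref{rho23}) and (\ref{rho34}), both $\rho_2(d)$ and $\rho_4(d)$ are at least $1/4$. Now (\ref{pat3}), applied to $D_i=Y_i-Y_i^d$, gives
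$$\frac1{48}\le\rho_2(d)\,(1-\rho_3(d))\,\rho_4(d)\le12\beta.$$
This is false for $\beta=10^{-4}$, and Lemma 4 follows. $\Box$

\section{Proof of Theorem 2.}

Let $N=\|x\|$. We may assume that $N$ is large, where ``large'' depends only on $F$. By symmetry, we may also assume that $x=(x_1,x_2)$ with $x_1\ge x_2\ge0$.

We first choose the strips. Take $p=(p_1,p_2)$ such that $p\cdot y\le\mu(y)$ for all $y$, and $p\cdot x=\mu(x)$. We may assume that $p_1\ge p_2\ge0$. Indeed, the lattice symmetry that moves $p$ into this sector preserves $\mu$ and does not decrease $p\cdot x$. Let
$$w=(0,1)\ \mbox{ if }p_2\le p_1/2,\qquad w=(-1,1)\ \mbox{ otherwise.}$$
In the first case, $p\cdot w\le p_1/2\le\nu/2$. In the second, $|p\cdot w|\le(p_1+p_2)/3\le\nu/3$. In both cases $\mu((1,0))\le\nu$, by symmetry and convexity. The function $\varphi(y)=\mu(y)-p\cdot y$ is non-negative and subadditive, and so
\begin{equation}\label{exc}
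\varphi(\pt{s}{r})\ge\varphi(\pt{0}{r})-\varphi(\pt{-s}{0})\ge\nu(|r|/2-2|s|).
\end{equation}

Let $b=10^{26}$ and $M=10kb=10^{43}$. Let $L=M^J$ be the largest power of $M$ that is at most $N^{0.1}$. Write $x=\pt{s(x)}{x_2}$, so that $N/2\le s(x)\le2N$, and set
$$m=\lfloor s(x)/L\rfloor,\qquad x'=\pt{Lm}{x_2}.$$
Then $C_1N^{0.9}\le m\le C_2N^{0.9}$, $\|x-x'\|<L$ and $\varphi(x')\le2\nu L$. We use the strips of Section 3 with these $w$ and $m$.

Next we truncate the arrays $H_i$. Let
$$g(r)=\mu(\pt{m}{r}),\qquad\Delta(r)=(m+|r|)^{1/2+\delta},\qquad\Delta_0=\Delta(10m).$$
For large $N$, we have $\Delta(r)\le g(r)/2$ for all $r$, and
\begin{equation}\label{small}
3(J+1)L\Delta_0\le N^{0.6}<\nu m.
\end{equation}
Let $\hat H_i(u,v)$ be the point closest to $H_i(u,v)$ in the interval
$$[\,g(v-u)-\Delta(v-u),\ g(v-u)+\Delta(v-u)\,].$$
The arrays $\hat H_i$ are non-negative, independent and identically distributed. Define $\hat f_a$ by (\ref{fa}) with $\hat H_i$ in place of $H_i$.

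Let ${\cal G}$ be the event that
\begin{equation}\label{good}
|T(y,z)-\mu(z-y)|\le(N+\|y\|+\|z\|)^{\delta/4}\|z-y\|^{1/2}\quad\mbox{for all }y,z\in\Z^2.
\end{equation}
By (\ref{kesten}) and (\ref{alex}), a given pair violates (\ref{good}) with probability at most $C_1\exp(-C_2(N+\|y\|+\|z\|)^{\delta/4})$. Summing over the pairs gives
\begin{equation}\label{pgood}
\Pb[{\cal G}^c]\le\exp(-N^{\delta/5}).
\end{equation}

We will use (\ref{good}) in the following form. Suppose that ${\cal G}$ occurs, $\rho\ge m$ and $\|y\|\le C(N^2+\rho)$. If $\|z-y\|\le C\rho$ or $T(y,z)\le C\rho$, then for large $N$,
\begin{equation}\label{use}
\|z-y\|\le C_1\rho\quad\mbox{and}\quad|T(y,z)-\mu(z-y)|\le\rho^{1/2+\delta}/10.
\end{equation}
To see this, let $D=\max\{\rho,\|z-y\|\}$. Since $N^2\le\rho^{2.5}$, the right side of (\ref{good}) is at most $CD^{1/2+2\delta/3}$. If $\|z-y\|>\rho$, this is less than $\mu(z-y)/2$, so $\mu(z-y)\le2T(y,z)$. In either case $D\le C_1\rho$, and (\ref{use}) follows.

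\medskip\noindent{\bf Lemma 5.} {\em On ${\cal G}$, we have $H_i(u,v)=\hat H_i(u,v)$ for $1\le i\le L$, $|u|\le N^2$ and all $v\in\Z$.}

\medskip\noindent{\bf Proof.} Let $y=\pt{(i-1)m}{u}$, $z=\pt{im}{v}$ and $\rho=m+|v-u|$. Note that $\mu(z-y)=g(v-u)\le\nu\rho$.

Suppose that a path in $G_i$ from $y$ to $z$ leaves the left road at $y'$ and reaches the right road at $z'$. Its cost is at least
$$\mu(y'-y)+T(y',z')+\mu(z-z').$$
If $\mu(y'-y)+\mu(z-z')\ge\nu\rho$, this is at least $g(v-u)$. Otherwise (\ref{use}) applies to $y'$ and $z'$, and by the triangle inequality the cost is at least $g(v-u)-\Delta(v-u)$.

For the upper bound, take an optimal path in $\Z^2$ from $y$ to $z$. Let $z'$ be its first vertex on $\Lambda_i$, and let $y'$ be its last vertex on $\Lambda_{i-1}$ before $z'$. The part from $y'$ to $z'$ is a path in $G_i$. By (\ref{use}), $T(y,z)\le g(v-u)+\Delta(v-u)/10\le C\rho$. So (\ref{use}) also applies to the pairs $y,y'$ and $z,z'$. Replacing the first and last parts of the path by roads gives
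$$H_i(u,v)\le T(y,z)+2\Delta(v-u)/10\le g(v-u)+\Delta(v-u).\quad\Box$$

The next lemma is deterministic.

\medskip\noindent{\bf Lemma 6.} {\em Let $n\le L$. Let $K_1,\dots,K_n$ be non-negative arrays such that
$$|K_i(u',v')-g(v'-u')|\le\Delta(v'-u')\quad\mbox{whenever }|u'|\le N^2.$$
Suppose that $|u|\le N^2/2$ and $\varphi(\pt{nm}{v-u})\le\nu m$. Then the minimum of $\sum_iK_i(u_{i-1},u_i)$ over the sequences with $u_0=u$ and $u_n=v$ is attained, and it is at most $\mu(\pt{nm}{v-u})+2L\Delta_0$. The steps $r_i=u_i-u_{i-1}$ of every minimizing sequence satisfy}
\begin{equation}\label{steps}
\max_i|r_i|\le10m\quad\mbox{\em and}\quad\sum_{i=1}^n\varphi(\pt{m}{r_i})\le\varphi(\pt{nm}{v-u})+3L\Delta_0.
\end{equation}

\noindent{\bf Proof.} By (\ref{exc}), $|v-u|\le6nm$. A sequence whose steps are all within $1$ of $(v-u)/n$ costs at most $\mu(\pt{nm}{v-u})+n(\nu+\Delta_0)$. This gives the upper bound, which is at most $CN$.

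Suppose that a sequence first leaves $[-N^2,N^2]$ at step $j$. Its cost is at least
$$\frac12\sum_{i\le j}g(r_i)\ge\frac12\,\mu(\pt{jm}{u_j-u})\ge CN^2.$$
So only the finitely many sequences inside $[-N^2,N^2]$ can be minimizing. For a minimizing sequence, subtracting $p\cdot\pt{nm}{v-u}$ from the upper bound gives
\begin{equation}\label{sumexc}
\sum_{i=1}^n\left[\varphi(\pt{m}{r_i})-\Delta(r_i)\right]\le\varphi(\pt{nm}{v-u})+2L\Delta_0.
\end{equation}
A term with $|r_i|\le10m$ is at least $-\Delta_0$. By (\ref{exc}), a term with $|r_i|>10m$ is at least $\nu|r_i|/5\ge2\nu m$. By (\ref{small}) and (\ref{sumexc}), there is no term of the second kind. Now (\ref{steps}) follows from (\ref{sumexc}). $\Box$

\medskip
For $0\le j\le J$, call a pair $(u,v)$ {\em $j$-admissible} if
$$|u|\le20(J-j)N\quad\mbox{and}\quad\varphi(\pt{M^jm}{v-u})\le3(J-j+1)L\Delta_0.$$
By (\ref{small}), such pairs satisfy the hypotheses of Lemma 6 with $n=M^j$. A boundary condition for $M^j$ strips is {\em $j$-admissible} if it is finite only on $j$-admissible pairs. For such $a$, Lemma 6 applies to the arrays $\hat H_i$, and on ${\cal G}$ it also applies to the arrays $H_i$. In both cases the minimizing sequences stay in $[-N^2,N^2]$. Hence, by Lemma 5,
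\begin{equation}\label{equal}
f_a=\hat f_a\quad\mbox{on }{\cal G}.
\end{equation}

Let $a_*$ be the boundary condition for $L$ strips that is $0$ at $(0,x_2)$ and infinite elsewhere. It is $J$-admissible, because $\varphi(x')\le2\nu L$.

\medskip\noindent{\bf Lemma 7.} {\em On ${\cal G}$, $|T({\bf 0},x)-\hat f_{a_*}|\le N^{0.45}$.}

\medskip\noindent{\bf Proof.} Consider a sequence of vertices ${\bf 0}=y_0,y_0',y_1,y_1',\dots,y_L,y_L'=x'$ with $y_i,y_i'\in\Lambda_i$. Let
$$S_1=\sum_{i=1}^LT(y_{i-1}',y_i)+\sum_{i=0}^LT(y_i,y_i'),\qquad
S_2=\sum_{i=1}^LT(y_{i-1}',y_i)+\sum_{i=0}^L\mu(y_i'-y_i).$$
We claim that
\begin{equation}\label{claim}
\min\{S_1,S_2\}\le\mu(x')+N^{0.6}\quad\mbox{implies}\quad|S_1-S_2|\le N^{0.43}.
\end{equation}
Under this hypothesis, each of the $2L+1$ increments of the sequence has $T\le CN$ or $\mu\le CN$. We apply (\ref{use}) with $\rho=N$ to the increments in turn. It shows that each has length at most $CN$, that all the vertices have norm at most $N^2$, and that $|T-\mu|\le N^{0.51}$ for each increment. So the sum of $\varphi$ over the increments is at most $CN^{0.61}$. By (\ref{exc}), $\|y_i'-y_i\|\le CN^{0.61}$ for all $i$. Now (\ref{good}) gives $|T(y_i,y_i')-\mu(y_i'-y_i)|\le N^{0.32}$, and (\ref{claim}) follows.

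Take an optimal path in $\Z^2$ from ${\bf 0}$ to $x'$. For $1\le i\le L$, let $y_i$ be its first vertex on $\Lambda_i$, and let $y_{i-1}'$ be its last vertex on $\Lambda_{i-1}$ before $y_i$. Then $S_1=T({\bf 0},x')\le\mu(x')+N^{0.6}$ and $f_{a_*}\le S_2$. By (\ref{claim}),
$$f_{a_*}\le T({\bf 0},x')+N^{0.43}.$$

Conversely, take the best path for $f_{a_*}$. Let $y_{i-1}'$ and $y_i$ be the vertices at which it leaves the left road and reaches the right road of $G_i$. Then $T({\bf 0},x')\le S_1$, and $S_2\le f_{a_*}\le\mu(x')+N^{0.6}$ by Lemma 6. By (\ref{claim}),
$$T({\bf 0},x')\le f_{a_*}+N^{0.43}.$$
Finally, $T(x,x')\le N^{0.2}$ by (\ref{good}). Lemma 7 now follows from (\ref{equal}). $\Box$

\medskip
We can now carry out the induction on scales. Let
$$V_j=4\Delta_0^2\,M^{(1-100\delta)j},\qquad\eta=10^{-51}.$$
Since $100\delta\log M\le\eta$, we have $V_{j+1}\ge(1-\eta)MV_j$.

\medskip\noindent{\bf Lemma 8.} {\em For $0\le j\le J$ and every $j$-admissible boundary condition $a$,}
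\begin{equation}\label{ind}
\Var(\hat f_a)\le V_j\quad\mbox{\em and}\quad\E\exp\left(|\hat f_a-\E\hat f_a|/\sqrt{V_j}\right)\le6.
\end{equation}

\noindent{\bf Proof.} Let $j=0$. By (\ref{exc}), admissible pairs have $|v-u|\le10m$. So $\hat f_a$ is within $\Delta_0$ of the constant $\min\{a(u,v)+g(v-u)\}$. Hence $|\hat f_a-\E\hat f_a|\le\sqrt{V_0}$, and (\ref{ind}) holds.

Suppose that (\ref{ind}) holds for some $j<J$. Let $a$ be $(j+1)$-admissible, and write $f=\hat f_a$ and $V=V_j$. Divide the $M^{j+1}$ strips into $M$ {\em pieces} of $M^j$ consecutive strips. Let $\E_i$ denote expectation over the $i$th piece alone.

Consider any minimizing sequence for $f$. By (\ref{steps}), the subadditivity of $\varphi$ and the bound $10Lm\le20N$, its heights at the two ends of the $i$th piece form a $j$-admissible pair. Fix the configuration outside this piece. For a $j$-admissible pair $(u,v)$, let $a'(u,v)$ be the minimum of $a$ plus the terms $\hat H$ outside the piece, over the sequences with heights $u$ and $v$ at the ends of the piece. For all other pairs let $a'=\infty$. As a function of the $i$th piece, $f$ is then a translate of $\hat f_{a'}$, and $a'$ is $j$-admissible. By the induction hypothesis,
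\begin{equation}\label{cond}
\E_i(f-\E_if)^2\le V\quad\mbox{and}\quad\E_i\exp\left(|f-\E_if|/\sqrt V\right)\le6.
\end{equation}

We first bound the exponential moment. Reveal the pieces in order, and let $X_1,\dots,X_M$ be the martingale increments of $f/\sqrt V$. Each $X_i$ is the conditional expectation of $(f-\E_if)/\sqrt V$ given the first $i$ pieces. By (\ref{cond}) and Jensen's inequality, given the first $i-1$ pieces, $X_i^2$ has mean at most $1$ and $e^{|X_i|}$ has mean at most $6$. For $|\lambda|\le1$,
$$e^{\lambda X_i}\le1+\lambda X_i+\lambda^2X_i^2/2+|\lambda|^3e^{|X_i|}.$$
Therefore
$$\E\exp\left(\lambda(f-\E f)/\sqrt V\right)\le\exp\left(M(\lambda^2/2+6|\lambda|^3)\right).$$
For $\lambda=\pm(V/V_{j+1})^{1/2}$, the right side is at most $e$. Since $2e<6$, this proves the second inequality in (\ref{ind}) for $j+1$.

For the variance, suppose to the contrary that $\Var(f)>V_{j+1}\ge(1-\eta)MV$. Consider the orthogonal decomposition of Efron and Stein (1981),
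$$f-\E f=\sum_{\emptyset\ne A\subset\{1,\dots,M\}}f_A,$$
in which $f_A$ depends only on the pieces in $A$ and $\E_if_A=0$ for $i\in A$. We have $f-\E_if=\sum_{A\ni i}f_A$. So by (\ref{cond}),
$$\sum_A|A|\,\E f_A^2\le MV,\quad\mbox{while}\quad\sum_A\E f_A^2>(1-\eta)MV.$$
It follows that
\begin{equation}\label{linear}
\sum_{|A|\ge2}\E f_A^2\le\eta MV\quad\mbox{and}\quad\sum_{i=1}^M\E f_{\{i\}}^2\ge(1-2\eta)MV.
\end{equation}
The variable $f_{\{i\}}$ is the conditional expectation of $f-\E_if$ given the $i$th piece. So (\ref{cond}) also gives
\begin{equation}\label{third}
\E f_{\{i\}}^2\le V\quad\mbox{and}\quad\E|f_{\{i\}}|^3\le36V^{3/2}.
\end{equation}

Group the pieces into $10k$ blocks of $b$ consecutive pieces, and let $\sigma=(bV)^{1/2}$. Let $Z_n$ be the sum of $f_{\{i\}}/\sigma$ over the pieces in the $n$th block. Since $\eta M/b=10^{-34}$, (\ref{linear}) and (\ref{third}) give
$$1-2\cdot10^{-34}\le\Var(Z_n)\le1.$$
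The Berry--Esseen theorem for independent centered summands bounds the distance to the normal distribution function by the sum of the third absolute moments, divided by the cube of the standard deviation of the sum (see van Beek (1972) for the constant). By (\ref{third}), this ratio is at most $37b^{-1/2}<\epsilon_0/2$. Hence each $Z_n$ satisfies (\ref{gauss}).

By (\ref{linear}) and Chebyshev's inequality,
$$\Pb\left[\left|\frac{f-\E f}{\sigma}-\sum_nZ_n\right|>\epsilon_0\right]\le\frac{10^{-34}}{\epsilon_0^2}<\frac{\epsilon_0}2.$$
By (\ref{equal}) and (\ref{pgood}), $\Pb[f_a\ne f]\le\epsilon_0/2$ for large $N$. So (\ref{add}) holds with $c=\E f$. Finally, $\sigma\ge\Delta_0\ge2\nu/\epsilon_0$ for large $N$. This contradicts Lemma 4 with $\ell=bM^j$. Hence $\Var(f)\le V_{j+1}$, and the induction is complete. $\Box$

\medskip\noindent{\bf Proof of Theorem 2.} Write $T=T({\bf 0},x)$ and $f=\hat f_{a_*}$. Since $Lm\le2N$ and $L\ge N^{0.1}/M$,
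$$V_J=4(11m)^{1+2\delta}L^{1-100\delta}\le CN^{1+2\delta}L^{-100\delta}\le CN^{1-8\delta}.$$
We have $0\le f\le CN$ and $\E T^4\le CN^4$. By Lemma 7, (\ref{pgood}) and the Cauchy--Schwarz inequality, $\E(T-f)^2\le CN^{0.9}$. Together with Lemma 8, this gives
$$\E(T-\E f)^2\le CN^{1-8\delta}.$$
This proves the variance bound, and it shows that $|\E T-\E f|\le CN^{1/2-4\delta}$. By Lemmas 7 and 8, for large $N$,
\begin{align*}
\Pb\left[|T-\E T|\ge N^{1/2-\delta}\right]&\le\Pb[{\cal G}^c]+\Pb\left[|f-\E f|\ge N^{1/2-\delta}/2\right]\\
&\le\exp(-N^{\delta/5})+6\exp(-CN^{3\delta}).
\end{align*}
Theorem 2 follows. $\Box$

\section{Proof of Theorem 3.}

We use the convex hull method of Alexander (1997), with Theorem 2 in place of (\ref{kesten}). Let $\alpha=1/2-\delta$ and $\psi(x)=\E T({\bf 0},x)$. The function $\psi$ is subadditive on $\Z^2$, and $\mu(x)\le\psi(x)\le C\|x\|$.

\medskip\noindent{\bf Lemma 9.} {\em Let $x\in\Z^2$ and $n=\|x\|/8$. If $n$ is large, there are $y,y'\in\Z^2$ of norm at most $n+1$ and $\lambda,\lambda'\ge0$ such that}
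$$x=\lambda y+\lambda'y'\quad\mbox{\em and}\quad\lambda\psi(y)+\lambda'\psi(y')\le\mu(x)+Cn^\alpha.$$

\noindent{\bf Proof.} Let $Q=\lceil n^2\rceil$. By Theorem 2, (\ref{alex}) and a union bound, there is a configuration in which optimal paths exist and the following two statements hold. First,
$$T({\bf 0},Qx)\le Q\mu(x)+Q.$$
Second, for all vertices $z,z'$ with $\|z\|\le n^4$ and $n\le\|z'-z\|\le n+1$,
$$T(z,z')\ge\psi(z'-z)-(n+1)^\alpha.$$

Follow an optimal path from ${\bf 0}$ to $Qx$, and cut it each time it first reaches distance at least $n$ from the previous cut. Let $y_1,\dots,y_I$ be the increments. They have norm at most $n+1$, and all but the last have norm at least $n$. Each of the first $I-1$ parts that starts within distance $n^4$ of the origin takes time at least $C_1n$, and the total time is at most $C_2Qn$. Since $CQ(n+1)\le n^4$, all the parts start within this distance, and $I\le CQ$. Using $\psi(y_I)\le Cn$, we obtain
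$$\sum_{i=1}^I\frac{y_i}Q=x\quad\mbox{and}\quad\sum_{i=1}^I\frac{\psi(y_i)}Q\le\mu(x)+Cn^\alpha.$$
Now minimize $\sum_i\lambda_i\psi(y_i)$ over all $\lambda_i\ge0$ with $\sum_i\lambda_iy_i=x$. This linear program is feasible, is bounded below, and has two equality constraints. So it has a minimizer with at most two non-zero coefficients. $\Box$

\medskip\noindent{\bf Proof of Theorem 3.} For large $x$, take $y,y',\lambda,\lambda'$ from Lemma 9, and let
$$z=x-\lfloor\lambda\rfloor y-\lfloor\lambda'\rfloor y'\in\Z^2.$$
Then $\|z\|\le2(n+1)\le\|x\|/2$. Since $\mu$ is a norm and $\mu\le\psi$,
$$\mu(z)\le(\lambda-\lfloor\lambda\rfloor)\psi(y)+(\lambda'-\lfloor\lambda'\rfloor)\psi(y').$$
By the subadditivity of $\psi$,
$$\psi(x)\le\lfloor\lambda\rfloor\psi(y)+\lfloor\lambda'\rfloor\psi(y')+\psi(z)\le\lambda\psi(y)+\lambda'\psi(y')+\psi(z)-\mu(z).$$
Therefore, by Lemma 9,
$$\psi(x)-\mu(x)\le C\|x\|^\alpha+\psi(z)-\mu(z).$$
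We repeat this step with $z$ in place of $x$ until the norm is bounded by a constant. The norm is at least halved each time, so the errors are bounded by a geometric series with sum $C\|x\|^\alpha$. Theorem 3 follows. $\Box$

\begin{center}
{\bf References}
\end{center}
\begingroup\parindent=0pt\parskip=3pt

Alexander, K. S. (1997). Approximation of subadditive functions and convergence rates in limiting-shape results. {\em Ann. Probab.} {\bf 25} 30--55.

Armstrong, S. and Bou-Rabee, A. (2026a). Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.

Armstrong, S. and Bou-Rabee, A. (2026b). Curvature and variance in lattice first-passage percolation. Preprint, github.com/nitromannitol/FPP-variance.

Auffinger, A., Damron, M. and Hanson, J. (2017). {\em 50 Years of First-Passage Percolation.} Amer. Math. Soc., Providence.

Basu, R., Sidoravicius, V. and Sly, A. (2026). Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214.

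Bena\"{\i}m, M. and Rossignol, R. (2008). Exponential concentration for first passage percolation through modified Poincar\'e inequalities. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 44} 544--573.

Benjamini, I., Kalai, G. and Schramm, O. (2003). First passage percolation has sublinear distance variance. {\em Ann. Probab.} {\bf 31} 1970--1978.

Chatterjee, S. (2014). {\em Superconcentration and Related Topics.} Springer, Cham.

Cox, J. T. and Durrett, R. (1981). Some limit theorems for percolation processes with necessary and sufficient conditions. {\em Ann. Probab.} {\bf 9} 583--603.

Damron, M., Hanson, J. and Sosoe, P. (2014). Subdiffusive concentration in first-passage percolation. {\em Electron. J. Probab.} {\bf 19}, no. 109.

Damron, M., Hanson, J. and Sosoe, P. (2015). Sublinear variance in first-passage percolation for general distributions. {\em Probab. Theory Related Fields} {\bf 163} 223--258.

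Damron, M. and Kubota, N. (2016). Rate of convergence in first-passage percolation under low moments. {\em Stoch. Proc. Appl.} {\bf 126} 3065--3076.

Efron, B. and Stein, C. (1981). The jackknife estimate of variance. {\em Ann. Statist.} {\bf 9} 586--596.

Hammersley, J. M. and Welsh, D. J. A. (1965). First-passage percolation, subadditive processes, stochastic networks and generalized renewal theory. In {\em Bernoulli, Bayes, Laplace Anniversary Volume} 61--110. Springer, Berlin.

Kesten, H. (1986). Aspects of first passage percolation. {\em Lecture Notes in Math.} {\bf 1180} 125--264. Springer, Berlin.

Kesten, H. (1993). On the speed of convergence in first-passage percolation. {\em Ann. Appl. Probab.} {\bf 3} 296--338.

Newman, C. M. and Piza, M. S. T. (1995). Divergence of shape fluctuations in two dimensions. {\em Ann. Probab.} {\bf 23} 977--1005.

OpenAI (2026). Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math.

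Tessera, R. (2018). Speed of convergence in first passage percolation and geodesicity of the average distance. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 54} 569--586.

Tsirelson, B. (2004). Nonclassical stochastic flows and continuous products. {\em Probab. Surveys} {\bf 1} 173--298.

van Beek, P. (1972). An application of Fourier methods to the problem of sharpening the Berry--Esseen inequality. {\em Z. Wahrsch. Verw. Gebiete} {\bf 23} 187--196.

van den Berg, J. and Kesten, H. (1985). Inequalities with applications to percolation and reliability. {\em J. Appl. Probab.} {\bf 22} 556--569.

Zhang, Y. (2007). Shape curvatures and transversal fluctuations in the first passage percolation model. arXiv:math/0701689.

\endgroup
\end{document}
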